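# The numbers $e\pi$ and $\log\pi$ are transcendental

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\pi e^{\alpha}$ is transcendental for every algebraic number $\alpha$, with an effective measure of approximation. In particular $e\pi$, $\pi/e$ and $\log\pi$ are transcendental. The proof combines Hermite's method with the values of quasimodular forms at the CM points of many discriminants.

## 1. Introduction

Roy [R] proves an effective Lindemann–Weierstrass theorem by combining a simple auxiliary function for $e^z$ with elimination and heights. That theorem settles Schanuel's conjecture for the numbers $e^\alpha$ with $\alpha$ algebraic. The conjecture also predicts that $\pi$ is transcendental over the field generated by these numbers. The following was known in this direction.

- By the Hermite–Lindemann theorem, $\pi e^\alpha$ is algebraic for at most one algebraic $\alpha$, and not for $\alpha=0$. This excludes no given $\alpha\ne0$. Similarly, at least one of $e+\pi$ and $e\pi$ is transcendental.
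- Brownawell [Br] and Waldschmidt [W1] proved that either $e^{\pi^2}$ is transcendental, or $e$ and $\pi$ are algebraically independent.
- Nesterenko [N] proved that $\pi$ and $e^\pi$ are algebraically independent.

Even the irrationality of $e\pi$, $\pi/e$ and $\log\pi$ has been a well-known open problem; see [W2] and, for a recent discussion, [Y]. (An elementary proof that $e\pi$ is irrational is claimed in [Ca]. To my knowledge it has not been accepted.)

Write $H(\gamma)$ for the largest absolute value of a coefficient of the minimal polynomial of $\gamma$ over $\mathbb Z$.

**Theorem.** *For every algebraic number $\alpha$, the number $\pi e^\alpha$ is transcendental. More precisely, for every $D\ge1$ there are effectively computable constants $c,w>0$ such that*
$$|\pi e^\alpha-\gamma|\ge c\,H(\gamma)^{-w}$$
*for all algebraic $\gamma$ of degree at most $D$. The exponent $w$ depends only on $D$ and the degree of $\alpha$.*

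**Corollary.**

1. *The numbers $e\pi$ and $\pi/e$ are transcendental and have finite irrationality exponents.*
2. *If $e^\lambda$ is algebraic, then $\log\pi+\lambda$ is transcendental. In particular $\log\pi$ and $\zeta'(0)=-\frac12\log2\pi$ are transcendental.*

For the first part take $\alpha=\pm1$. For the second, if $\alpha=-\log\pi-\lambda$ were algebraic, then $\pi e^\alpha=e^{-\lambda}$ would contradict the theorem.

We do not prove that $e$ and $\pi$ are algebraically independent, or that $e+\pi$ is irrational. The argument needs the relation between them to be multiplicative.

### The method

A quadratic polynomial $Q=a\tau^2+b\tau+c$ determines a solution $y(\tau,Q)$ of a differential system of rank three over $\mathbb Q(j)$. If $Q$ is integral and positive definite, this solution takes an algebraic value at the root of $Q$. At the cusp, one of its natural coordinates is $a/(2\pi i)$.

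Suppose $1/(2\pi i)=\beta e^\alpha$ with $\beta$ algebraic. We replace that coordinate by $a\beta e^{\alpha z}$, and construct a polynomial in $z,j,y$ that vanishes to high order at $z=0$ and at the cusp, for all $a\le N$. Its degree in $y$ is $O(N)$. Its coefficients in the basis $z^l/l!$ have size $e^{CT}$, where $T$ is the order at the cusp and *$C$ does not depend on $N$*.

Moving $z$ only rescales $Q$, so we can differentiate at $z=1$ without introducing transcendental numbers. The product formula then forces vanishing at many CM points of discriminant at most $N^2$ in absolute value. A Wronskian turns this into a polynomial in $\mathbb Z[j]$ with singular moduli among its roots. Their heights are of order $\log N$, which is too large for the coefficients of that polynomial.

Several ingredients are classical. Divided powers in $z$ come from Hermite and Siegel. The use of a cusp together with CM points, and the estimate for denominators of products, come from the theory of G-functions [Bo, A]. Integral $q$-expansions are used as in [BDGP, N]. The Wronskian is that of Shidlovskii's lemma [S], and we bound its multiplicities by heights, as in Roth's lemma. The use of enough points to impose a fixed proportion of all possible conditions was suggested by the recent proof that $\pi$ has irrationality exponent 2 [O]. No result of [O] is used.

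**Notation.** The letter $C$ denotes positive *absolute* constants, which may change from line to line. The length $\|f\|$ of a polynomial is the sum of the absolute values of its coefficients. The house of an algebraic number is the largest absolute value of its conjugates.

## 2. Modular coordinates

Let $q=e^{2\pi i\tau}$ and $\theta=q\,d/dq$. We use the Eisenstein series $E_2,E_4,E_6\in1+q\mathbb Z[[q]]$, the invariant $j\in q^{-1}+\mathbb Z[[q]]$, and Ramanujan's equations [Z]
$$\theta E_2=\frac{E_2^2-E_4}{12},\qquad \theta E_4=\frac{E_2E_4-E_6}{3},\qquad \theta E_6=\frac{E_2E_6-E_4^2}{2}.$$
Put $\phi=E_6/E_4\in1+q\mathbb Z[[q]]$. Then
$$\theta j=-j\phi,\qquad \frac{E_4}{\phi^2}=\frac j{j-1728},\qquad \frac{\theta\phi}{\phi}=\frac{E_2}6+\frac\phi3-\frac{E_4}{2\phi}.\tag{1}$$
Let $\mathfrak H^\circ$ be the upper half-plane with the points where $j\in\{0,1728\}$ removed. It is connected. On it, $\phi$ is holomorphic and nowhere zero, and $j$ is a local coordinate.

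For $Q=a\tau^2+b\tau+c$ with $(a,b,c)\in\mathbb C^3$, put
$$x_0=2\pi i\,Q(\tau),\qquad x_1=Q'(\tau),\qquad x_2=\frac a{2\pi i}.$$
These satisfy
$$\theta x_0=x_1,\qquad\theta x_1=2x_2,\qquad\theta x_2=0.\tag{2}$$
Define $y=y(\tau,Q)=(y_0,y_1,y_2)$ by
$$y_0=\phi x_0,\qquad y_1=6x_1+E_2x_0,\qquad y_2=\phi^{-1}\bigl(144x_2+12E_2x_1+E_2^2x_0\bigr).$$
We write this as $y=U(q)x$. Both $U$ and $144\,U^{-1}$ have entries in $\mathbb Z[[q]]$. For each $\tau\in\mathfrak H^\circ$, the map $Q\mapsto y(\tau,Q)$ is a linear isomorphism.

For $g\in SL_2(\mathbb Z)$ with bottom row $(g_{21},g_{22})$, put $(Q|g)(\tau)=(g_{21}\tau+g_{22})^2Q(g\tau)$.

**Lemma 1.** *Let $R=12j(j-1728)$. Then $R\,dy/dj=Gy$, where*
$$G=\begin{pmatrix}2j+6912&-2(j-1728)&0\\ j&0&-(j-1728)\\ 0&2j&-2j-6912\end{pmatrix}.$$
*Moreover $y(g\tau,Q)=y(\tau,Q|g)$ for $g\in SL_2(\mathbb Z)$.*

*Proof.* Put $(w_0,w_1,w_2)=(y_0/\phi,\,y_1,\,\phi y_2)$. Ramanujan's equation for $E_2$ and (2) give
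$$\theta w_0=\frac{w_1-E_2w_0}6,\qquad\theta w_1=\frac{w_2-E_4w_0}{12},\qquad\theta w_2=\frac{E_2w_2-E_4w_1}6.$$
The system follows from (1), since $R\,d/dj=-12(j-1728)\phi^{-1}\theta$.

The transformation law holds for $y_0$ because $\phi$ has weight 2. The first two rows of the system then give it for $y_1$ and $y_2$. ∎

Now regard $j,y_0,y_1,y_2$ also as indeterminates. Let $\mathcal P(L,\delta)\subset\mathbb C[j,y]$ be the space of polynomials of degree at most $L$ in $j$ and total degree at most $\delta$ in $y$, where $\delta\ge1$. For $f\in\mathbb C[j,y]$, define a holomorphic function on $\mathfrak H^\circ$ by
$$f\langle Q\rangle(\tau)=f\bigl(j(\tau),y(\tau,Q)\bigr).$$
Let $\partial$ be the derivation of $\mathbb C(j)[y]$ with $\partial j=1$ and $\partial y=R^{-1}Gy$. By Lemma 1, it corresponds to $d/dj$ on the functions $f\langle Q\rangle$.

For $u\ge0$ put
$$\ell_u=\prod_{k=1}^{2\delta}\operatorname{lcm}\bigl(1,\dots,\lfloor u/k\rfloor\bigr),\qquad \mathcal D_u=144^\delta\,\ell_u\,R^u\,\frac{\partial^u}{u!},$$
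where an empty lcm is 1. Chebyshev's bound $\operatorname{lcm}(1,\dots,m)\le C^m$ gives
$$\ell_u\le(2\delta)^{Cu}.\tag{3}$$

**Lemma 2.** *If $f\in\mathcal P(L,\delta)$, then $\mathcal D_uf\in\mathcal P(L+u,\delta)$ and*
$$\|\mathcal D_uf\|\le C^{L+\delta}(2\delta)^{Cu}\|f\|.$$
*If $f$ has integer coefficients, so does $\mathcal D_uf$.*

*Proof.* Put $\nabla=R\partial$. Then
$$R^u\partial^u=(\nabla-(u-1)R')\cdots(\nabla-R')\nabla .$$
The factor $\nabla-kR'$ maps $\mathcal P(L+k,\delta)$ into $\mathcal P(L+k+1,\delta)$, and multiplies lengths by at most $C(L+\delta+k+1)$. Hence
$$\|R^u\partial^uf/u!\|\le C^u\binom{L+\delta+u}{u}\|f\|.$$
With (3), this proves the first two assertions.

For integrality, let $\mathcal B=\mathbb Z((q))=\mathbb Z((1/j))$. Regard $x_0,x_1,x_2$ as indeterminates, and embed $\mathbb Q(j)[y]$ in $\mathbb Q((q))[x]$ by $y=U(q)x$. Define $\theta$ on the $x_i$ by (2). The computation in Lemma 1 shows that $\partial$ extends as $(\theta j)^{-1}\theta$.

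Consider the ring homomorphism $\mathcal T=\sum_{u\ge0}t^u\partial^u/u!$. Since $\mathcal T(j^k)=(j+t)^k$ for $k\in\mathbb Z$, it maps $\mathcal B$ into $\mathcal B[[t]]$. Thus $\mathcal T(q)/q\in1+t\mathcal B[[t]]$. Put
$$\lambda=\log\bigl(\mathcal T(q)/q\bigr)=\sum_{k\ge1}\lambda_kt^k.$$
Then $d\lambda/dt=\mathcal T(\partial q/q)$ lies in $\mathcal B[[t]]$, so $k\lambda_k\in\mathcal B$. Since $\frac d{dt}\mathcal T=\mathcal T\partial$ and $\partial=(\partial q/q)\theta$, integrating (2) gives
$$\mathcal Tx_2=x_2,\qquad\mathcal Tx_1=x_1+2\lambda x_2,\qquad\mathcal Tx_0=x_0+\lambda x_1+\lambda^2x_2.$$
So if $f$ has integer coefficients, $\mathcal Tf$ is a polynomial in $\lambda$ of degree at most $2\delta$ with coefficients in $\mathcal B[x][[t]]$.

For $m\le2\delta$, each coefficient of $\lambda^m$ up to order $t^u$ is a sum of products $\lambda_{k_1}\cdots\lambda_{k_m}$ with $k_1\ge\dots\ge k_m\ge1$ and $\sum k_i\le u$. Here $k_i\le u/i$, so $\ell_u$ times such a product lies in $\mathcal B$.

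Therefore $\ell_u\partial^uf/u!\in\mathcal B[x]$, and $\mathcal D_uf\in\mathcal B[y]$. The coefficients of $\mathcal D_uf$ in $y$ thus lie in $\mathbb Q[j]\cap\mathbb Z((1/j))=\mathbb Z[j]$. ∎

## 3. CM points

From now on $d$ denotes an integer greater than 4 with $d\equiv0,3\pmod4$. Let $\mathcal R_d$ be the set of primitive, reduced, positive definite integral forms $Q=a\tau^2+b\tau+c$ with $4ac-b^2=d$. Reduced means that $-a<b\le a\le c$, with $b\ge0$ if $a=c$. Put
$$\tau_Q=\frac{-b+i\sqrt d}{2a},\qquad Y_Q=\operatorname{Im}\tau_Q=\frac{\sqrt d}{2a},\qquad j_Q=j(\tau_Q),$$
$$h(d)=\#\mathcal R_d,\qquad S(d)=\sum_{Q\in\mathcal R_d}Y_Q.$$

We use the following facts on complex multiplication [Co, §§7, 10, 11, 13]. The lattice $\mathbb Z+\mathbb Z\tau_Q$ has as its ring of multipliers the order of discriminant $-d$. The numbers $j_Q$, for all $d$ and all $Q\in\mathcal R_d$, are distinct algebraic integers different from $0$ and $1728$. For fixed $d$, they form a complete set of conjugates over $\mathbb Q$.

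We have $Y_Q\ge\sqrt3/2$, and $j-q^{-1}$ is bounded for $\operatorname{Im}\tau\ge\sqrt3/2$. Hence
$$\bigl|\log^+|j_Q|-2\pi Y_Q\bigr|\le C.\tag{4}$$

Put $E_2^*=E_2-3/(\pi\operatorname{Im}\tau)$ and $\psi_Q=(E_2^*E_4/E_6)(\tau_Q)$. At $\tau=\tau_Q$ we have $x_0=0$, $x_1=i\sqrt d$ and $x_2=-x_1/(4\pi Y_Q)$. Therefore
$$y(\tau_Q,Q)=i\sqrt d\;(0,\ 6,\ 12\psi_Q).\tag{5}$$
The next lemma is essentially due to Masser [M, Appendix I].

**Lemma 3.** *Let $Q,Q_1\in\mathcal R_d$. If an automorphism $\sigma$ of $\mathbb C$ sends $j_Q$ to $j_{Q_1}$, then it sends $\psi_Q$ to $\psi_{Q_1}$. In particular $\psi_Q\in\mathbb Q(j_Q)$.*

*Proof.* For a lattice $\Lambda$ with Weierstrass zeta function $\zeta(w;\Lambda)$, Legendre's relation gives a unique number $s(\Lambda)$ for which
$$\zeta^*(w;\Lambda)=\zeta(w;\Lambda)-s(\Lambda)w-\frac{\pi\bar w}{\operatorname{area}(\mathbb C/\Lambda)}$$
is $\Lambda$-periodic. The function $s$ is homogeneous of degree $-2$, and $s(\mathbb Z+\mathbb Z\tau)=\frac{\pi^2}3E_2^*(\tau)$.

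Take $\Lambda=\mathbb Z+\mathbb Z\tau_Q$ and $\Lambda'=(i\sqrt d)^{-1}\Lambda$. Then $\Lambda'$ contains $\Lambda$ with index $d$. The function
$$\zeta^*(w;\Lambda')-\sum_{p\in\Lambda'/\Lambda}\zeta^*(w+p;\Lambda)$$
is entire and periodic, so it is constant. Applying $\partial/\partial w$ and letting $w\to0$ gives
$$\sum_{0\ne p\in\Lambda'/\Lambda}\wp(p;\Lambda)=s(\Lambda')-d\,s(\Lambda)=-2d\,s(\Lambda).$$
Since $g_2=\frac{4\pi^4}3E_4$ and $g_3=\frac{8\pi^6}{27}E_6$, we obtain
$$\psi_Q=-\frac{g_2}{3d\,g_3}\sum_{0\ne p\in\Lambda'/\Lambda}\wp(p;\Lambda).$$

The sum runs over the abscissae of the nonzero points in the common kernel of the two endomorphisms with square $-d$. The right side is unchanged by isomorphisms of Weierstrass curves, and it commutes with $\sigma$. This proves the lemma. ∎

**Lemma 4.** *There is an absolute constant $c_0>0$ with the following property. Call $d\le N^2$ good if $S(d)\ge c_0h(d)\log N$. Then, for all large integers $N$,*
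$$\sum_{d\text{ good}}S(d)\ge c_0N^3\log N,\qquad\sum_{d\le N^2}h(d)\le N^3,\qquad\max_{d\le N^2}S(d)\le N^2.$$

*Proof.* A reduced form with $d\le N^2$ satisfies $3a^2\le3ac\le N^2$. For each $a\le N$ there are $2a$ choices of $b$ and at most $N^2/(3a)$ choices of $c$. This gives the second bound. For fixed $d$, the pair $(a,b)$ determines $c$, and $Y_Q\le N/(2a)$. This gives the third.

Now consider the forms with
$$1\le a\le N/4,\qquad1\le b\le a,\qquad\gcd(a,b)=1,\qquad\frac{N^2}{8a}\le c\le\frac{N^2}{4a}.$$
They are primitive and reduced. They satisfy $N^2/4\le d\le N^2$, so $Y_Q\ge N/(4a)$. With $\varphi$ denoting Euler's function, it follows that
$$\sum_{d\le N^2}S(d)\ge\frac{N^3}{64}\sum_{a\le N/4}\frac{\varphi(a)}{a^2}\ge2c_0N^3\log N$$
for a suitable $c_0$. By the second bound, the $d$ that are not good contribute at most $c_0N^3\log N$. ∎

## 4. An arithmetic zero estimate

Let $\mathcal E=\sum_iy_i\,\partial/\partial y_i$ be Euler's operator, and put $\rho=\binom{\delta+3}3$.

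**Proposition 5.** *Let $P_0,\dots,P_{n-1}\in\mathcal P(L,\delta)$ have integer coefficients and not all be zero, and assume $L\ge2\rho n$. Let $\tilde P_0,\dots,\tilde P_{n-1}\in\mathcal P(L,\delta)$ generate the same $\mathbb C[\mathcal E]$-module as the $P_l$.*

*Let $\mathcal G$ be a finite set of integers $d$. Suppose that for each $d\in\mathcal G$ there is $Q_d\in\mathcal R_d$ such that all the functions $\tilde P_v\langle Q_d\rangle$ vanish to order at least $L$ at $\tau_{Q_d}$. Then there is a subset $\mathcal G'\subset\mathcal G$, omitting at most $\delta$ elements, such that*
$$\frac L{2\rho}\sum_{d\in\mathcal G'}\sum_{Q\in\mathcal R_d}\log^+|j_Q|\ \le\ \log\max_{0\le u<\rho n}\sum_{l<n}\|\mathcal D_uP_l\|.$$

*Proof.* Let $\mathcal F$ be the complex span of the functions $P_l\langle Q\rangle$, for all $l$ and all $Q\in\mathbb C^3$. Expand
$$P_l\langle Q\rangle=\sum_{|\mathbf m|\le\delta}f_{l,\mathbf m}(\tau)\,a^{m_0}b^{m_1}c^{m_2}.$$
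The $\rho n$ functions $f_{l,\mathbf m}$ span $\mathcal F$. They are not all zero, because $Q\mapsto y(\tau,Q)$ is onto. So $r=\dim\mathcal F$ satisfies $1\le r\le\rho n$.

For $Q\in\mathbb C^3$, let $\mathcal F_Q$ be the span of the functions $\tilde P_v\langle Q\rangle$ with $v<n$. For any $f$, the function $(\mathcal Ef)\langle Q\rangle$ is the derivative at $t=1$ of the polynomial map $t\mapsto f\langle tQ\rangle$. It therefore lies in the span of the $f\langle tQ\rangle$. The hypothesis on modules now gives
$$\mathcal F=\sum_{Q\in\mathbb C^3}\mathcal F_Q.\tag{6}$$

*Step 1: $\dim\mathcal F_{Q_d}\ge r/\rho$ for all but at most $\delta$ elements $d\in\mathcal G$.*

Suppose there are more than $\delta$ exceptions. Let $\Sigma$ be the union of the $SL_2(\mathbb Z)$-orbits of the corresponding forms $Q_d$. By Lemma 1, composition with $g$ maps $\mathcal F_Q$ isomorphically onto $\mathcal F_{Q|g}$. Hence $\dim\mathcal F_Q<r/\rho$ for every $Q\in\Sigma$.

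The group $SL_2(\mathbb Z)$ is Zariski dense in $SL_2(\mathbb C)$, which acts transitively on each quadric $4ac-b^2=d$. So the Zariski closure of $\Sigma$ contains more than $\delta$ distinct irreducible quadrics. No nonzero polynomial of degree at most $\delta$ can then vanish on $\Sigma$.

We may therefore choose $\rho$ forms $Q^{(1)},\dots,Q^{(\rho)}\in\Sigma$ whose evaluation maps are a basis for the dual of the space of such polynomials. Each $\tilde P_v\langle Q\rangle$ is a polynomial of degree at most $\delta$ in $Q$. Hence it is a linear combination, with constant coefficients, of the $\tilde P_v\langle Q^{(i)}\rangle$. By (6),
$$r\le\sum_{i=1}^{\rho}\dim\mathcal F_{Q^{(i)}}<r,$$
a contradiction. Let $\mathcal G'$ be the set of non-exceptional $d$.

*Step 2: the Wronskian.*

Let $\mathsf M(j)$ be the $r\times\rho n$ matrix whose row $u$, for $0\le u<r$, lists the coefficients of the monomials in $y$ in $\mathcal D_uP_0,\dots,\mathcal D_uP_{n-1}$. By Lemma 2, its entries lie in $\mathbb Z[j]$.

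Substituting $y=y(\tau,Q)$ and expanding in $a,b,c$ multiplies $\mathsf M$ on the right by a matrix $\mathsf S(\tau)$ that is holomorphic and invertible on $\mathfrak H^\circ$. The resulting matrix has entries $144^\delta\ell_uR^u\,\frac1{u!}\,d^uf_{l,\mathbf m}/dj^u$. Thus, for any basis $f_1,\dots,f_r$ of $\mathcal F$,
$$\mathsf M(j(\tau))=\operatorname{diag}\bigl(144^\delta\ell_uR^u/u!\bigr)\cdot\mathsf W(\tau)\cdot\mathsf B\cdot\mathsf S(\tau)^{-1},\tag{7}$$
where $\mathsf W=(d^uf_i/dj^u)_{u,i}$ is the Wronskian matrix and $\mathsf B$ is a constant matrix of rank $r$.

The $f_i$ are linearly independent holomorphic functions on a connected domain, so $\det\mathsf W\not\equiv0$. Hence $\mathsf M$ has a nonzero $r\times r$ minor $V\in\mathbb Z[j]$. Expanding this determinant gives
$$\|V\|\le\prod_{u<r}\sum_{l<n}\|\mathcal D_uP_l\|.\tag{8}$$
By (7), $V(j(\tau))$ is $\det\mathsf W$ times a holomorphic function on $\mathfrak H^\circ$, whichever basis is used.

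*Step 3: the roots of $V$.*

For $d\in\mathcal G'$, choose a basis of $\mathcal F$ that contains a basis of $\mathcal F_{Q_d}$. At least $r/\rho$ columns of $\mathsf W$ then vanish to order at least $L-r\ge L/2$ at $\tau_{Q_d}$. So $j_{Q_d}$ is a root of $V$ of multiplicity at least $rL/(2\rho)$. Since $V$ has rational coefficients, the same holds for every $j_Q$ with $Q\in\mathcal R_d$.

By Landau's inequality, the product of $\max(1,|\xi|)$ over the roots $\xi$ of $V$, counted with multiplicity, is at most $\|V\|$. Take logarithms, use (8), and divide by $r$. ∎

## 5. The auxiliary polynomial

Fix an algebraic number $\alpha$, a positive integer $\nu$ such that $\nu\alpha$ is an algebraic integer, and an integer $\kappa\ge1$. Put
$$\omega=\frac{e^{-\alpha}}{2\pi i}.$$
The theorem will follow from the next statement.

**Proposition 6.** *There are positive integers $N,\delta$, depending only on $\kappa$, and an integer $T_0=T_0(\alpha,\kappa)$, with the following property. For an integer $T\ge T_0$, there is no algebraic number $\beta$ satisfying all of these conditions:*

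- *$[\mathbb Q(\alpha,\beta):\mathbb Q]\le\kappa$;*
- *for some positive integer $\mu\le e^{T/\delta}$, the number $\mu\beta$ is an algebraic integer of house at most $e^{T/\delta}$;*
- *$|\beta-\omega|\le e^{-NT}$.*

Assume that such a $\beta$ exists. We shall choose first $\varepsilon\in(0,1)$ small in terms of $\kappa$, then $N$ large in terms of $\kappa$ and $\varepsilon$, and finally $T$ large. Put
$$\delta=\Bigl\lceil\frac{18\kappa N}{\varepsilon^2}\Bigr\rceil,\qquad L=\lceil\varepsilon T\rceil,\qquad n=\Bigl\lceil\frac{\varepsilon T\log N}{\log T}\Bigr\rceil,\qquad M_a=\Bigl\lceil\frac{TN}{a\log T}\Bigr\rceil\quad(1\le a\le N).$$
We require $N\ge3$ and $2\delta\le N^2$.

The symbols $O(\cdot)$ and $o(\cdot)$ refer to $T\to\infty$ with $\alpha,\kappa,\varepsilon,N$ fixed, and are uniform in $\beta$. All estimates are asserted for $T$ large in terms of these four quantities. A factor $e^{o(T)}$ can thus be absorbed in $e^{CT}$, and **the constants $C$ remain absolute**. We have
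$$n,M_a=o(T),\qquad n\log n\sim\varepsilon T\log N,\qquad M_a\log M_a\sim TN/a.\tag{9}$$

Fix an absolute constant $q_0\in(0,1)$ such that $qj(q)$ and $U(q)$ are holomorphic in a neighbourhood of the disc $|q|\le q_0$.

**Lemma 7.** *There are $P_0,\dots,P_{n-1}\in\mathcal P(L,\delta)$, with integer coefficients and not all zero, such that*
$$\sum_{l<n}\|P_l\|\le e^{CT}\tag{10}$$
*and the following holds. Put*
$$P(z,j,y)=\sum_{l<n}P_l(j,y)\frac{z^l}{l!},\qquad\Phi(z,q,x)=q^LP\bigl(z,j(q),U(q)x\bigr).$$
*For $1\le a\le N$, $0\le k<T$ and $0\le m<M_a$, the coefficient of $q^kz^m$ in*
$$\Phi(z,q,x_0,x_1,a\beta e^{\alpha z})$$
*is the zero polynomial in $x_0,x_1$.*

*Proof.* We use Siegel's lemma in the following form. Consider $s'$ homogeneous linear equations in $s\ge2\kappa s'$ unknowns. Suppose their coefficients are integers of a number field of degree at most $\kappa$, with house at most $B\in\mathbb N$. Then there is a nonzero solution in $\mathbb Z^s$ with entries at most $X=2sB$ in absolute value.

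Indeed, the archimedean places give at most $\kappa s'$ real linear forms. On $\{0,\dots,X\}^s$, each takes its values in an interval of length $X^2/2$. Since $(X+1)^s>X^{2\kappa s'}$, there are two points at which all these forms differ by at most $1/2$. At the difference of these points, each equation takes a value that is an algebraic integer of house less than 1, hence zero.

Our unknowns are the coefficients of the $P_l$. Their number is
$$n(L+1)\binom{\delta+3}3\ge\binom{\delta+2}2\frac{\varepsilon^2\delta\,T^2\log N}{3\log T}.$$
The number of equations is at most
$$\binom{\delta+2}2T\sum_{a\le N}M_a\le\binom{\delta+2}2\frac{3N\,T^2\log N}{\log T}.$$
By the choice of $\delta$, the ratio is at least $2\kappa$.

It remains to bound the coefficients. For a monomial $f\in\mathcal P(L,\delta)$, the expression $q^Lf(j(q),U(q)x)$ lies in $\mathbb Z[[q]][x]$. As a polynomial in $x$, it has length at most $C^{L+\delta}$ when $|q|\le q_0$. By Cauchy's inequality, its coefficient of $q^k$ has length at most $e^{CT}$ for $k<T$.

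For $0\le p\le\delta$, the $m$-th derivative of $(z^l/l!)(a\beta e^{\alpha z})^p$ at $z=0$ vanishes if $m<l$. Otherwise it equals
$$\binom ml(p\alpha)^{m-l}(a\beta)^p.$$
After multiplication by $\nu^{M_1}\mu^\delta$, this is an algebraic integer of house at most $e^{T+o(T)}$, because $m<M_1=o(T)$.

So the equations, written in terms of derivatives at $z=0$, have integral coefficients of house at most $e^{CT}$. The number of unknowns is $e^{o(T)}$, and Siegel's lemma gives (10). ∎

**Lemma 8.** *Let $1\le a\le N$, $|z|\le2$, $|q|\le q_0/2$ and $x_0,x_1=O(1)$. Then*
$$\bigl|\Phi(z,q,x_0,x_1,a\omega e^{\alpha z})\bigr|\le e^{CT}\bigl(|q|^T+e^{-TN/(2a)}\bigr).$$

*Proof.* By (10), $|\partial\Phi/\partial x_2|\le e^{CT}$ when $|z|\le2$, $|q|\le q_0$ and $x=O(1)$. Replacing $\omega$ by $\beta$ therefore changes the value by at most $e^{CT-NT}$.

Write
$$\Phi(z,q,x_0,x_1,a\beta e^{\alpha z})=\sum_{k\ge0}F_k(z)q^k.$$
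On the disc $|z|\le M_a$ we have $|z^l/l!|\le e^{M_a}=e^{o(T)}$, and $|a\beta e^{\alpha z}|^p\le e^{o(T)}$ for $p\le\delta$. So the left side is at most $e^{CT}$ for $|z|\le M_a$ and $|q|\le q_0$. Hence $|F_k(z)|\le e^{CT}q_0^{-k}$ on that disc.

For $k<T$, the function $F_k$ vanishes to order at least $M_a$ at $0$. For $|z|\le2$, Schwarz's lemma and (9) give
$$|F_k(z)|\le e^{CT}q_0^{-k}(2/M_a)^{M_a}\le e^{CT}q_0^{-k}e^{-TN/(2a)}.$$
Now sum separately over $k<T$ and over $k\ge T$. ∎

## 6. Vanishing at CM points

For $0\le v<n$, define
$$\tilde P_v=n!\,\nu^n\,\frac{\partial^v}{\partial z^v}\Big|_{z=1}P\bigl(z,j,e^{\alpha(z-1)}y\bigr)=n!\,\nu^n\sum_{k=0}^v\binom vk(\alpha\mathcal E)^{v-k}\,\frac{\partial^kP}{\partial z^k}(1,j,y).$$
These polynomials lie in $\mathcal P(L,\delta)$ and have coefficients in $\mathbb Z[\nu\alpha]$. Since $n=o(T)$, the bound (10) shows that every Galois conjugate satisfies
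$$\|\tilde P_v^\sigma\|\le n!\,e^{CT}.\tag{11}$$

The derivatives of $P$ at $z=1$ of order less than $n$ span the same vector space as the $P_l$. The formula for $\tilde P_v$ is triangular with nonzero constant diagonal. Hence the $\tilde P_v$ and the $P_l$ generate the same $\mathbb C[\mathcal E]$-module.

**Lemma 9.** *Suppose $\varepsilon$ is small enough and $N$ is large enough in terms of $\kappa$. Then for every good $d$ there is $Q\in\mathcal R_d$ such that all the functions $\tilde P_v\langle Q\rangle$ vanish to order at least $L$ at $\tau_Q$.*

*Proof.* Let $K=\mathbb Q(\alpha,i\sqrt d)$, which has degree at most $2\kappa$. Partition $\mathcal R_d$ according to conjugacy of the $j_Q$ over $K$. Choose a class on which the mean $\bar Y$ of the $Y_Q$ is largest, and let $Q$ belong to this class. Since $d$ is good,
$$\bar Y\ge S(d)/h(d)\ge c_0\log N.\tag{12}$$

Let $F=K(j_Q)$. For an embedding $\sigma:F\to\mathbb C$, define $Q_\sigma\in\mathcal R_d$ by $\sigma(j_Q)=j_{Q_\sigma}$, and put $Y_\sigma=Y_{Q_\sigma}$. The mean of $Y_\sigma$ over all embeddings is $S(d)/h(d)\le\bar Y$. Its mean over the embeddings that are the identity on $K$ is $\bar Y$. These form a proportion at least $1/(2\kappa)$ of all embeddings.

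Fix $u<L$ and $v<n$, and put
$$\xi=(\mathcal D_u\tilde P_v)\bigl(j_Q,y(\tau_Q,Q)\bigr).$$
Since $R(j_Q)\ne0$, it suffices to show that $\xi=0$.

By (5) and Lemma 3, $\xi\in F$. The coefficients of $\mathcal D_u\tilde P_v$ are algebraic integers by Lemma 2, and so is $j_Q$. The points $y(\tau_Q,Q)$ range over a finite set independent of $T$, and the degree in $y$ is at most $\delta$. Hence $\xi$ has a denominator that is $O(1)$.

*A bound at every embedding.* We have $u\le\varepsilon T$ and $2\delta\le N^2$, and $\mathcal D_u\tilde P_v$ has degree at most $2L$ in $j$. Lemma 2, together with (4), (9) and (11), gives
$$\log|\sigma\xi|\le CT+C\varepsilon T(\log N+Y_\sigma).\tag{13}$$

*A better bound when $\sigma$ is the identity on $K$.* We claim that in this case
$$\log|\sigma\xi|\le CT+C\varepsilon T(\log N+Y_\sigma)-TY_\sigma.\tag{14}$$
If $Y_\sigma$ is below a fixed absolute constant, this follows from (13) by enlarging $C$. So we may assume that $Y_\sigma$ is large. Since $1/j$ is a local coordinate at $q=0$, there is then a holomorphic inverse branch $\tau(j)$ through $\tau_{Q_\sigma}$ on the disc $|j-j_{Q_\sigma}|\le1$. It satisfies $|\tau(j)-\tau_{Q_\sigma}|\le1$ and $|q|\le q_0/2$.

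On the bidisc $|z-1|\le1$, $|j-j_{Q_\sigma}|\le1$, consider
$$\Psi(z,j)=P\bigl(z,\ j,\ e^{\alpha(z-1)}y(\tau(j),Q_\sigma)\bigr).$$
Let $a\le N$ be the leading coefficient of $Q_\sigma$. Let $x_0,x_1,x_2$ be the coordinates of $(\tau(j),Q_\sigma)$ from Section 2. They are $O(1)$, and
$$e^{\alpha(z-1)}x_2=e^{\alpha(z-1)}\frac a{2\pi i}=a\omega e^{\alpha z}.$$
Therefore
$$\Psi(z,j)=q^{-L}\,\Phi\bigl(z,\ q,\ e^{\alpha(z-1)}x_0,\ e^{\alpha(z-1)}x_1,\ a\omega e^{\alpha z}\bigr).$$
We have $Y_\sigma\le N/(2a)$ and $\bigl|\log|q|+2\pi Y_\sigma\bigr|\le2\pi$. Lemma 8 now gives
$$\log|\Psi(z,j)|\le CT+2\pi LY_\sigma-TY_\sigma\tag{15}$$
on the bidisc.

The embedding $\sigma$ fixes $\alpha$ and $i\sqrt d$. By (5) and Lemma 3, it sends $y(\tau_Q,Q)$ to $y(\tau_{Q_\sigma},Q_\sigma)$. Hence
$$\sigma\xi=\Bigl(144^\delta\,\ell_u\,R(j_{Q_\sigma})^u\,n!\,\nu^n\,v!\Bigr)\cdot\frac1{u!\,v!}\,\frac{\partial^{u+v}\Psi}{\partial j^u\,\partial z^v}(1,j_{Q_\sigma}).$$
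By Cauchy's inequality, the second factor satisfies the bound (15). By (3), (4) and (9), the logarithm of the absolute value of the first factor is at most $CT+C\varepsilon T(\log N+Y_\sigma)$. This proves (14).

*The norm.* Suppose $\xi\ne0$. Average (13) and (14) over all embeddings and use (12). We obtain
$$-O(1)\le\frac{\log|\operatorname{Norm}_{F/\mathbb Q}\xi|}{[F:\mathbb Q]}\le T\Bigl(C_1+C_1\varepsilon\bar Y-\frac{\bar Y}{2\kappa}\Bigr),$$
with an absolute constant $C_1\ge1$. Choose $\varepsilon=1/(4C_1\kappa)$, and require $c_0\log N\ge8C_1\kappa$. The right side is then at most $-C_1T$. This is impossible for large $T$, so $\xi=0$. ∎

## 7. Conclusion

**Proof of Proposition 6.** Fix $\varepsilon$ as in Lemma 9. For large $T$ we have $L\ge2\rho n$, since $n=o(T)$. So Proposition 5 applies with $\mathcal G$ the set of good $d$.

The right side of that proposition involves the original polynomials $P_l$, and only derivatives of order $u<\rho n=o(T)$. By Lemma 2 and (10),
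$$\log\max_{u<\rho n}\sum_{l<n}\|\mathcal D_uP_l\|\le CT.$$

For the left side, (4) and Lemma 4 give
$$\sum_{d\in\mathcal G'}\sum_{Q\in\mathcal R_d}\log^+|j_Q|\ge2\pi\bigl(c_0N^3\log N-\delta N^2\bigr)-CN^3\ge c_0N^3\log N,$$
provided $N$ is large in terms of $\kappa$ and $\varepsilon$. Since $L\ge\varepsilon T$, Proposition 5 yields
$$\frac{\varepsilon T}{2\rho}\,c_0N^3\log N\le CT.$$
But $\rho\le C\kappa^3\varepsilon^{-6}N^3$. Hence
$$\log N\le C\kappa^3\varepsilon^{-7},$$
with $C$ absolute.

Choose $N$, depending only on $\kappa$, so that it satisfies the earlier requirements and violates this inequality. Then choose $T_0$ so that all the estimates hold for $T\ge T_0$. This contradicts the existence of $\beta$. All the choices are effective. ∎

**Proof of the Theorem.** Apply Proposition 6 with $\kappa=2D\,[\mathbb Q(\alpha):\mathbb Q]$. Let $\gamma$ have degree at most $D$, and put $H=H(\gamma)$. We may assume $|\gamma-\pi e^\alpha|\le|\pi e^\alpha|/2$, so that $|\gamma|\ge|\pi e^\alpha|/2$.

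Put $\beta=1/(2i\gamma)$, so that $[\mathbb Q(\alpha,\beta):\mathbb Q]\le\kappa$. Let $a_0$ be the constant term of the minimal polynomial of $\gamma$, and put $\mu=2|a_0|\le2H$. Then $\mu\beta=|a_0|/(i\gamma)$ is an algebraic integer. By Cauchy's bound for the roots of a polynomial, its house is at most $2H$.

Take $T=\max\bigl(T_0,\lceil\delta\log2H\rceil\bigr)$. The first two conditions of Proposition 6 hold, so the third fails: $|\beta-\omega|>e^{-NT}$. Therefore
$$|\pi e^\alpha-\gamma|=2\,|\gamma|\,|\pi e^\alpha|\,|\beta-\omega|\ge|\pi e^\alpha|^2e^{-NT}\ge c\,H^{-N\delta},$$
with $c=c(\alpha,D)>0$. This is the required inequality, with $w=N\delta$. As $D$ is arbitrary, $\pi e^\alpha$ is transcendental. ∎
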